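\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cat}{\mathcal{C}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\pres}{\mathcal{P}}
\newcommand{\Ore}{\mathcal{O}re}
\newcommand{\FP}{\mathit{FP}}
\newcommand{\Lin}{\operatorname{Lin}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\abs}[1]{\lvert #1\rvert}

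\title[Finiteness properties from monoidal Ore categories]{Finiteness properties from\\monoidal Ore categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a necessary and sufficient condition for the fundamental groups of a monoidal Ore category with finitely many components to be of type $F_n$. Unlike Witzel's criterion, it requires no Garside family and assumes nothing about stabilizers or descending links. A version for topological full groups involves only the module of locally constant functions.

We deduce that the R\"over--Nekrashevych group of every contracting self-similar group is of type $F_\infty$. We also determine the finiteness properties of all twisted Brin--Thompson groups. The sufficiency conjectured by Belk and Zaremsky holds, while the converse holds only after a correction.
\end{abstract}

\maketitle

Witzel's criterion \cite[Theorem~3.12]{Wit19} derives finiteness properties of a group from a right-Ore category $\cat$ of which it is a fundamental group. Given a locally finite Garside family closed under factors and a height function with finite sublevel sets, it states that $\pi_1(\cat,*)$ is of type $F_n$ provided that
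\begin{itemize}
\item[(\textsc{stab})] the groups of units $\cat^\times(x,x)$ are of type $F_n$, and
\item[(\textsc{lk})] the descending links $\abs{E(x)}$ are $(n-1)$-connected for $x$ of large height.
\end{itemize}
This criterion, its extensions to topological full groups \cite{SWZ19,Li21}, and the related frameworks \cite{Thu17,FH24} give sufficient conditions only, and they all need control over stabilizers. As is pointed out in \cite{Wit19}, the method says nothing once (\textsc{stab}) fails.

We replace both hypotheses by a condition that is necessary as well as sufficient, for categories whose objects can be placed side by side. The condition concerns a single module $\Omega$, which records the ways of cutting an object in two (see Sections~\ref{sec:basics} and~\ref{sec:cuts} for definitions). Throughout, $1 \le n \le \infty$.

\begin{introtheorem}\label{thm:monoidal}
Let $\cat$ be a monoidal right-Ore category with finitely many components, and let $\Omega$ be its module of cuts.
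\begin{enumerate}
\item The groups $\pi_1(\cat,x)$ are all of type $\FP_n$ if and only if $\Ore(\cat)$ is finitely generated as a monoidal groupoid and $\Omega$ is of type $\FP_n$.
\item For $n \ge 2$, they are all of type $F_n$ if and only if $\Ore(\cat)$ is finitely presented as a monoidal groupoid and $\Omega$ is of type $\FP_n$.
\end{enumerate}
\end{introtheorem}

The theorem applies to the categories underlying $F$, $V$, $\mathit{BF}$ and $\mathit{BV}$, and to those of the R\"over--Nekrashevych and Brin--Thompson groups. For categories of bisections \cite{Li21}, whose fundamental groups are topological full groups, a much smaller module suffices. Let $L$ be the functor $U \mapsto C(U,\Z)$ on the category of embeddings between clopen sets (see Section~\ref{sec:embeddings}).

\begin{introtheorem}\label{thm:full}
Let $\G$ be a purely infinite minimal ample groupoid with compact unit space and finitely generated $H_0(\G)$, and let $\Gamma$ be its topological full group. Then $\Gamma$ is of type $\FP_n$ if and only if it is finitely generated and $L$ is of type $\FP_n$. For $n \ge 2$, it is of type $F_n$ if and only if it is finitely presented and $L$ is of type $\FP_n$.
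\end{introtheorem}

In the examples below $L$ can be resolved by hand, although Witzel's criterion does not apply.

\begin{introtheorem}\label{thm:contracting}
The R\"over--Nekrashevych group $V_d(G)$ of a contracting self-similar group $G$ is of type $F_\infty$.
\end{introtheorem}

Nekrashevych proved that these groups are finitely presented and asked, for those that come from expanding maps, whether they are of type $F_\infty$ \cite{Nek18}. This was known for the Grigorchuk group \cite{BM16}, for a class containing the \v{S}uni\'c groups \cite{SZ21}, and when $G$ itself is of type $F_\infty$ \cite{SZ21,SWZ19}.

\begin{introtheorem}\label{thm:twisted}
Let $G$ act on a non-empty countable set $S$. The twisted Brin--Thompson group $SV_G$ is of type $F_n$ (respectively $\FP_n$) if and only if
\begin{enumerate}
\item $G$ is of type $F_n$ (respectively $\FP_n$),
\item $G$ has finitely many orbits of $k$-element subsets of $S$ for all finite $k \le n$, and
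\item the stabilizer of each $k$-element subset is of type $\FP_{n-k}$ for $1 \le k < n$.
\end{enumerate}
\end{introtheorem}

Belk and Zaremsky conjectured this with $F_{n-k}$ in place of $\FP_{n-k}$ \cite[Conjecture~H]{BZ22}, and the conjecture was extended to non-faithful actions in \cite{FWZ26}. Sufficiency was known for $n = 1,2,\infty$ \cite{BZ22,Zar24,FWZ26} and open otherwise. Theorem~\ref{thm:twisted} proves it for all $n$. The necessity part of the theorem is essentially due to Belk and Zaremsky \cite[Section~2]{Zar24}. The change from $F$ to $\FP$ cannot be avoided:

\begin{introtheorem}\label{thm:counter}
There is a group $G$ of type $F_\infty$ with a faithful, highly transitive action on a countable set $S$ such that $SV_G$ is of type $F_\infty$ but the point stabilizers are not finitely presented.
\end{introtheorem}

So the converse in the conjecture, as originally worded, fails for all $n \ge 3$. That converse is asserted in \cite[Remark~2.8]{Zar24} and, for $n=\infty$, in \cite[Theorem~B]{FWZ26}. It is obtained through wreath products, but the relevant theorem \cite{BCK15} only yields type $\FP_{n-k}$.

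To prove Theorems~\ref{thm:monoidal} and~\ref{thm:full} we view the trivial modules of all the fundamental groups together as one algebra, and resolve it by adjoining variables. This construction is Tate's \cite{Tat57}, and the passage to a linear resolution is modelled on Quillen's cotangent complex \cite{Qui70}. Cell structures on monoidal groupoids have been used in a similar spirit for homological stability \cite{GKR18}. What we add is that finitely many variables give complexes of finite type over each group. Morse theory enters only through theorems of Farley \cite{Far03} and Matui \cite{Mat15}, which start the induction.

Our criteria do not replace Witzel's for categories without a product, such as those of $T$ and $\mathit{BT}$. In Theorems~\ref{thm:contracting} and~\ref{thm:twisted}, finite presentability is taken from the literature.

Section~\ref{sec:basics} collects the basic notions. Theorems~\ref{thm:monoidal} and~\ref{thm:full} are proved in Sections~\ref{sec:monoidal} and~\ref{sec:bisections}. Section~\ref{sec:examples} contains the examples, and with them the proofs of Theorems~\ref{thm:contracting}, \ref{thm:twisted} and~\ref{thm:counter}.

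\section{Categories and modules}\label{sec:basics}

As in \cite{Wit19}, categories are small, $\cat(x,y)$ is the set of morphisms from $y$ to $x$, and morphisms compose like maps. A category is \emph{right-Ore} if it is cancellative and has common right-multiples. It then embeds in the groupoid $\R = \Ore(\cat)$ of fractions $fg^{-1}$, and $\Gamma_x = \R(x,x)$ is the fundamental group $\pi_1(\cat,x)$.

\subsection{Products and presentations}

We call $\cat$ \emph{monoidal} if it comes with a strictly associative, faithful functor $\oplus \colon \cat \times \cat \to \cat$. No unit object is required. The product extends to $\R$ by $fg^{-1} \oplus f'g'^{-1} = (f \oplus f')(g \oplus g')^{-1}$. This formula shows that $\Gamma_x \times \Gamma_y \to \Gamma_{x \oplus y}$ is injective.

Let $\pres$ consist of a finite alphabet and finitely many arrows between non-empty words. The \emph{Squier complex} $\Sq(\pres)$ is the cube complex whose $k$-cubes are the words in letters and arrows that contain $k$ arrows. Its fundamental groupoid $\D(\pres)$, based at the vertices, is the free monoidal groupoid on $\pres$. The vertex groups are the diagram groups of \cite{GS97}.

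\begin{theorem}[Farley \cite{Far03}]\label{thm:farley}
The complex $\Sq(\pres)$ is aspherical. If it has finitely many components, then their fundamental groups are of type $F_\infty$.
\end{theorem}

Farley's arrows are the relations of a semigroup presentation. Loops and repeated arrows are reduced to that case by subdividing them with new letters.

We say that $\R$ is \emph{finitely generated as a monoidal groupoid} if for some $\pres$ there is a product-preserving functor $\varphi \colon \D(\pres) \to \R$ that is full and essentially surjective. Such a functor is bijective on components. We say that $\R$ is \emph{finitely presented} if, in addition, there are finitely many loops $r$ such that the kernel of $\varphi$ on each vertex group is generated by the conjugates of the loops $1_u \oplus r \oplus 1_v$. Here the words $u$ and $v$ may be empty.

\begin{lemma}\label{lem:low}
Suppose that $\R$ has finitely many components. Then it is finitely generated (presented) as a monoidal groupoid if and only if all $\Gamma_x$ are finitely generated (presented).
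\end{lemma}

\begin{proof}
Given $\varphi$, each $\Gamma_x$ is a quotient of a diagram group, which is finitely presented by Theorem~\ref{thm:farley}. Up to conjugacy, $1_u \oplus r \oplus 1_v$ depends only on $r$ and on the components of $u$ and $v$. So finitely many $r$ impose finitely many relations on each diagram group.

Conversely, let all $\Gamma_x$ be finitely generated. Take a letter for each component and send it to an object of that component. For any two letters $s,t$ take an arrow from the word $st$ to the letter of the corresponding component, and send it to an arbitrary isomorphism. Add a loop at each letter for each generator of its group. The resulting $\varphi$ is bijective on components and surjective on vertex groups, hence full. If the $\Gamma_x$ are finitely presented, then the finitely many kernels are finitely generated as normal subgroups.
\end{proof}

\subsection{Modules}

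A \emph{module} over a category $\I$ is a covariant functor from $\I$ to abelian groups. The \emph{free module} on an object $x$ is $\Z\I(-,x)$. Finite generation and type $\FP_n$ are defined by means of free modules, as they are for groups. Recall that for $n \ge 2$ a group is of type $F_n$ if and only if it is finitely presented and of type $\FP_n$ \cite[Section~VIII.7]{Bro82}.

All chain complexes are non-negatively graded. A complex is \emph{of finite type} if it receives a quasi-isomorphism from a complex of finitely generated projective modules. This is the case if its homology is a module of type $\FP_\infty$ in a single degree. For groups, the property is preserved by induction from subgroups.

\begin{lemma}\label{lem:type}
Let $C$ be a complex.
\begin{enumerate}
\item If $C$ is the union of subcomplexes $0 = C^{-1} \subseteq C^0 \subseteq \cdots$ such that $C^p/C^{p-1}$ is of finite type and vanishes below degree $p$, then $C$ is of finite type.
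\item Let $C$ be of finite type, let $k \ge 1$, and let $H_i(C) = 0$ for $0 < i < k$. Then $H_0(C)$ is of type $\FP_k$. It is of type $\FP_{k+1}$ if and only if $H_k(C)$ is finitely generated.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), choose complexes $F^p$ of finitely generated projectives mapping quasi-isomorphically to the quotients. After splitting off an exact initial segment, $F^p$ vanishes below degree $p$. By the horseshoe lemma these assemble to a complex with underlying module $\bigoplus_p F^p$ that maps quasi-isomorphically to $C$.

For (2), we may assume that $C$ consists of finitely generated projectives. By Schanuel's lemma, $H_0(C)$ is of type $\FP_{k+1}$ if and only if the module of $k$-cycles is finitely generated. The module of $k$-boundaries always is.
\end{proof}

\section{Finiteness properties of monoidal Ore categories}\label{sec:monoidal}

In this section $\cat$ is as in Theorem~\ref{thm:monoidal}. Let $\R^+$ be obtained from $\R$ by adjoining a unit object $0$, whose only morphism is its identity.

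\subsection{The module of cuts}\label{sec:cuts}

A \emph{context} of $x$ in $z$ is a triple $(u,g,v)$ with $g \in \R^+(z,u \oplus x \oplus v)$, taken up to isomorphisms of $u$ and $v$. That is, $(u,g,v)$ is identified with $(u',g(a \oplus 1_x \oplus b),v')$ for $a \in \R^+(u,u')$ and $b \in \R^+(v,v')$. Contexts compose by nesting and form a category $\K$ with the same objects as $\R^+$. We write $P_x$ for the free $\K$-module on $x$.

A \emph{cut} of $z$ is a context of $0$ in $z$. The \emph{module of cuts} $\Omega$ is the kernel of the augmentation $P_0 \to \Z$. For example, in the category of binary forests the cuts of the object $1$ are the dyadic rationals in $[0,1]$.

\begin{observation}\label{obs:fg}
A $\K$-module $N$ is finitely generated if and only if $N(z)$ is finitely generated over $\Gamma_z$ for every $z$.
\end{observation}

\begin{proof}
There are finitely many components. Consequently there are also finitely many $\Gamma_z$-orbits of contexts of a given $x$ in $z$.
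\end{proof}

\subsection{Models}

Modules over $\R^+$ have the convolution product
\[
(M \otimes N)(z) = \bigoplus_{x,y} \Z\R^+(z,x \oplus y) \otimes_{\Gamma_x \times \Gamma_y} \big(M(x) \otimes_\Z N(y)\big),
\]
where $x$ and $y$ run through representatives of the components. The free $\R^+$-modules $Q_x$ satisfy $Q_x \otimes Q_y = Q_{x \oplus y}$. The group $\Gamma_x \times \Gamma_y$ acts freely on $\R^+(z,x \oplus y)$, so convolution with a module that takes values in free abelian groups is exact.

The constant functor $\Lambda = \Z$ is an algebra for this product. Unwinding the definitions, a $\Lambda$-bimodule is the same as a $\K$-module. Moreover $P_x = \Lambda \otimes Q_x \otimes \Lambda$, and $\Omega$ is the kernel of the multiplication $\Lambda \otimes \Lambda \to \Lambda$.

Assume from now on that $\R$ is finitely generated, and fix $\varphi \colon \D(\pres) \to \R$. Let $A^0$ be the tensor algebra on the following generators. For each letter $a$ take a copy of $Q_{\varphi(a)}$ in degree $0$, and for a word $u$ let $[u] \in A^0(\varphi(u))$ be the product of the canonical generators. For each arrow $r \colon u \to v$ take a copy of $Q_{\varphi(u)}$ in degree $1$, whose canonical generator has boundary $\varphi(r)^{-1}[v] - [u]$.

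Then $A^0(z)$ is the cellular chain complex of $\Sq(\pres)$ with coefficients in the local system $\Z\R(z,\varphi(-))$. In other words,
\begin{equation}\label{eq:squier}
A^0(z) \cong \Z\Gamma_z \otimes_{\Z D} C_*(Y),
\end{equation}
where $Y$ is the universal cover of the component corresponding to $z$ and $D$ is its deck group. Since $D \to \Gamma_z$ is onto, the augmentation $\varepsilon \colon A^0 \to \Lambda$ induces $H_0(A^0) = \Lambda$.

Given a cycle $c \in A_k(x)$ in a differential graded tensor algebra $A$, we can \emph{adjoin a variable}: we add a generating module $Q_x$ in degree $k+1$ whose canonical generator has boundary $c$. A \emph{model} is an algebra obtained from $A^0$ by adjoining finitely many variables of degree at least $2$. It is a \emph{$k$-model} if $H_0(A) = \Lambda$ and $H_i(A) = 0$ for $0 < i < k$. Thus $A^0$ is a $1$-model. The homology of a model consists of $\K$-modules.

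\begin{lemma}\label{lem:finite1}
If $A$ is a model, then $A(z)$ is of finite type over $\Gamma_z$ for every $z$.
\end{lemma}

\begin{proof}
By \eqref{eq:squier} and Theorem~\ref{thm:farley}, each $A^0(y)$ is chain homotopy equivalent to a complex of finitely generated free $\Gamma_y$-modules. Since there are finitely many components, this property is preserved by convolution.

Filter $A$ by the total degree $p$ of the adjoined variables in a monomial. The boundary of a variable has smaller filtration degree than the variable. So the $p$th quotient is a finite direct sum of complexes
\[
A^0 \otimes Q_{x_1} \otimes A^0 \otimes \cdots \otimes Q_{x_m} \otimes A^0
\]
shifted up by $p$. Now apply Lemma~\ref{lem:type}(1).
\end{proof}

\begin{lemma}\label{lem:linear1}
For every $k$-model $A$ there is a complex $\Lin A$ of finitely generated free $\K$-modules with $H_0(\Lin A) \cong \Omega$, with $H_i(\Lin A) = 0$ for $0 < i < k$, and with $H_k(\Lin A) \cong H_k(A)$.
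\end{lemma}

\begin{proof}
Let $A$ be the tensor algebra on the graded module $W$, and let $J = \ker \varepsilon$. Then $H_i(J) = 0$ for $i < k$ and $H_k(J) = H_k(A)$. There is an exact sequence
\[
0 \to A \otimes W \otimes A \to A \otimes A \to A \to 0,
\]
whose first map is $a \otimes w \otimes b \mapsto aw \otimes b - a \otimes wb$. We give the first term the induced differential, and set
\[
\Lin A = \Lambda \otimes_A (A \otimes W \otimes A) \otimes_A \Lambda = \Lambda \otimes W \otimes \Lambda.
\]

The sequence splits as a sequence of graded left $A$-modules. Hence $\Lambda \otimes W \otimes A \to \Lambda \otimes A$ is injective with cokernel $\Lambda$. Restricting this map gives an exact sequence
\begin{equation}\label{eq:conormal}
0 \to \Lambda \otimes W \otimes J \to \Lambda \otimes J \to J/J^2 \to 0.
\end{equation}
The snake lemma, applied to $0 \to J \to A \to \Lambda \to 0$ in the last factor, now gives an exact sequence of complexes of bimodules
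\[
0 \to J/J^2 \to \Lin A \to \Omega \to 0.
\]
It remains to see that $H_i(J) \to H_i(J/J^2)$ is bijective for $i \le k$.

Filter $\Lambda \otimes W \otimes J$ by the degree $q$ of the middle factor. The $q$th quotient has homology $\Lambda \otimes W_q \otimes H_*(J)$, which vanishes below degree $k+q$. So the first two terms of \eqref{eq:conormal} have no homology below degree $k$, and neither does the third. Moreover $H_k(J/J^2)$ is the cokernel of
\[
\Lambda \otimes W_0 \otimes H_k(J) \to \Lambda \otimes H_k(J), \qquad \lambda \otimes w \otimes h \mapsto \lambda\varepsilon(w) \otimes h - \lambda \otimes wh.
\]
This cokernel is $\Lambda \otimes_{A_0} H_k(J)$. It equals $H_k(J)$ because $A_0$ acts on homology through $H_0(A) = \Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:monoidal}]
By Lemma~\ref{lem:low} it suffices to prove (1), and we may assume that $\R$ is finitely generated. So there is a $1$-model.

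Suppose that $A$ is a $k$-model. By Lemmas~\ref{lem:finite1}, \ref{lem:linear1} and~\ref{lem:type}(2), all $\Gamma_z$ and $\Omega$ are of type $\FP_k$. The same lemmas and Observation~\ref{obs:fg} show that the following are equivalent:
\begin{itemize}
\item[(a)] every $\Gamma_z$ is of type $\FP_{k+1}$;
\item[(b)] every $H_k(A)(z)$ is finitely generated over $\Gamma_z$;
\item[(c)] the $\K$-module $H_k(A)$ is finitely generated;
\item[(d)] $\Omega$ is of type $\FP_{k+1}$.
\end{itemize}
If they hold, adjoin one variable of degree $k+1$ for each cycle in a finite generating set of $H_k(A)$. This leaves $A$ unchanged in degrees at most $k$ and kills $H_k(A)$, so it produces a $(k+1)$-model. The theorem follows by induction on $k$.
\end{proof}

\begin{remark}
The assumption on components cannot be dropped. For $\cat = \D(\pres)$ the algebra $A^0$ has no higher homology, by Theorem~\ref{thm:farley}. The proof of Lemma~\ref{lem:linear1} does not use the assumption, so $\Omega$ is of type $\FP_\infty$. But $\Z \wr \Z$ is a diagram group over a finite presentation \cite{GS99}, and it is not of type $\FP_2$.
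\end{remark}

\section{Finiteness properties of categories of bisections}\label{sec:bisections}

For topological full groups we can work with commutative algebras. This is what makes the module smaller.

\subsection{The category of embeddings}\label{sec:embeddings}

Let $\G$ be an ample groupoid with compact Hausdorff unit space $X$. It need not be Hausdorff or effective. An \emph{embedding} of a clopen set $V$ in a clopen set $U$ is a compact open bisection with source $V$ and range in $U$. Let $\I$ be the category of embeddings between non-empty clopen sets, and put $\Gamma_U = \I^\times(U,U)$. The \emph{topological full group} is $\Gamma = \Gamma_X$. The $\Gamma_U$ are fundamental groups of the category of bisections \cite[Section~2.1]{Li21}, which is right-Ore and is monoidal under concatenation.

We write $P_V$ for the free $\I$-module on $V$. The $\I$-module $L$ has $L(U) = C(U,\Z)$, with embeddings acting by transport and extension by zero.

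We assume that $\G$ is \emph{purely infinite and minimal}, meaning that every non-empty clopen set embeds as a proper subset in every non-empty clopen set. The isomorphism classes $[U]$ of objects of $\I$ then form a commutative semigroup $H$ under disjoint union. The following argument goes back to Cuntz \cite{Cun81}.

\begin{observation}\label{obs:group}
The semigroup $H$ is a group. In particular, if $V \subsetneq U$ and $V' \subsetneq U'$ with $[U] = [U']$, then every isomorphism $V \to V'$ extends to an isomorphism $U \to U'$.
\end{observation}

\begin{proof}
Every equation $a = b + x$ has a solution in $H$, and a commutative semigroup with this property is a group.
\end{proof}

The group $H$ is $H_0(\G)$, and we assume that it is finitely generated.

\subsection{Commutative algebras}

Let $\B$ be a Boolean algebra of clopen subsets of $X$. An \emph{algebra} over $\B$ consists of complexes of abelian groups $A(U)$, $U \in \B$, with $A(\emptyset) = \Z$, and of chain maps
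\[
A(U) \otimes A(V) \to A(U \sqcup V) \qquad \text{for disjoint } U,V \in \B
\]
that are unital, associative and graded commutative. An example is the constant algebra $\Lambda = \Z$.

We call $A$ \emph{free} on a set of homogeneous generators $w \in A(U_w)$, with non-empty \emph{supports} $U_w$, if the following holds: $A(U)$ has as a basis, up to signs, the products of sets of generators whose supports partition $U$. We call these products \emph{monomials}. We require that sending the generators of degree $0$ to $1$ defines a map of algebras $\varepsilon \colon A \to \Lambda$, compatible with the differentials.

Let $\Lin A(U)$ be the quotient of the complex $\bigoplus_{V \subseteq U} A(V)$ by the relations
\[
\delta(ab) = \varepsilon(b)\delta(a) + \varepsilon(a)\delta(b),
\]
where $\delta$ denotes the inclusion of a summand. If $A$ is free, then the $\delta(w)$ with $U_w \subseteq U$ form a basis of $\Lin A(U)$. Sending $\delta(a)$ to $\varepsilon(a)1_V$ for $a \in A(V)$ defines a map $\Lin A(U) \to C(U,\Z)$.

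\begin{lemma}\label{lem:linear2}
Let $A$ be a free algebra over the algebra of all clopen sets. Let $k \ge 1$, and suppose that $\varepsilon$ induces $H_0(A) \cong \Lambda$ and that $H_i(A) = 0$ for $0 < i < k$. Then $H_0(\Lin A) \cong L$ and $H_i(\Lin A) = 0$ for $0<i<k$, and $\delta$ induces an isomorphism $H_k(A) \cong H_k(\Lin A)$.
\end{lemma}

\begin{proof}
Let $\B$ be a finite subalgebra. Call a monomial with support in $\B$ \emph{connected} if no proper non-empty subproduct has support in $\B$. In a monomial with support in $\B$, the sets of factors whose joint support lies in $\B$ form a Boolean algebra. So the monomial is a product of connected ones in a unique way. Hence the restriction $A|_\B$ is free on the connected monomials. Furthermore $\Lin A(U)$ is the direct limit of the complexes $\Lin(A|_\B)(U)$. We may therefore work over a finite $\B$, with $L(U)$ replaced by the group of $\B$-measurable functions.

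For each atom $a$ choose a generator $t_a$ of degree $0$ with support $a$, and put $t_V = \prod_{a \subseteq V} t_a$. Replace every other generator $w$ of degree $0$ by $w - t_{U_w}$. This gives a new free generating set, consisting of the $t_a$ and of generators that lie in $J = \ker \varepsilon$. The power $J^p$ is spanned by the monomials with at least $p$ factors of the second kind. Comparing bases, we see that $\delta$ induces an exact sequence
\[
0 \to J/J^2 \to \Lin A \to L \to 0.
\]
Since $H_i(J) = 0$ for $i < k$ and $H_k(J) = H_k(A)$, it suffices to show that $J^2$ has no homology below degree $2k$.

Let $W(V)$ be the quotient complex of $(J/J^2)(V)$ by the monomials that contain some $t_a$. Filter $(J^p/J^{p+1})(U)$ by the number of factors $t_a$, which the differential cannot decrease. The associated graded complex is a direct sum of tensor products
\[
W(V_1) \otimes \cdots \otimes W(V_p), \qquad V_1, \ldots, V_p \subseteq U \text{ disjoint and non-empty}.
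\]
We show by induction on $U$ that $J^2(U)$ has no homology below degree $2k$ and that $W(U)$ has none below degree $k$.

For $p \ge 2$ all the $V_i$ are proper subsets of $U$. The first claim therefore follows from the induction hypothesis and the K\"unneth formula, as $J^p = 0$ for large $p$. Consequently $(J/J^2)(U)$ has no homology below degree $k$. The kernel of $(J/J^2)(U) \to W(U)$ is filtered by the $W(V)$ with $V \subsetneq U$, so it has none either. The second claim follows.
\end{proof}

\subsection{The initial algebra}

From now on algebras are defined over all clopen sets and carry an action of the groupoid $\I^\times$ that is compatible with products. To \emph{adjoin a variable} for a cycle $c \in A_k(V)$ is to add one free generator $y_e$ of degree $k+1$ for each embedding $e$ of $V$ in $X$. Its support is the range of $e$, and $\partial y_e = e \cdot c$. This adds a free summand $P_V$ to $\Lin A$. If $H_0(A) = \Lambda$, then $H_i(A)$ is an $\I$-module, with inclusions acting by multiplication, and the isomorphisms in Lemma~\ref{lem:linear2} are isomorphisms of $\I$-modules.

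Write $H$ as the direct sum of cyclic groups generated by $x_1, \ldots, x_r$, $r \ge 1$. Let $m_i$ be the order of $x_i$, with $m_i = 0$ for infinite order. Put $x_0 = -(x_1 + \cdots + x_r)$ and $m_0 = 0$. Then the relations
\begin{equation}\label{eq:matrix}
x_i = \sum_{j=0}^r a_{ij}x_j, \qquad \text{where } a_{ii} = 2 + m_i \text{ and } a_{ij} = 1 \text{ for } j \ne i,
\end{equation}
present $H$ as an abelian group. Choose clopen sets $X_i$ of class $x_i$. For each $i$ choose embeddings $s_e$ in $X_i$ whose ranges partition $X_i$ and of which $a_{ij}$ have source $X_j$.

A \emph{tile} of type $i$ is an embedding $t$ of $X_i$ in $X$, labelled by $i$. Its \emph{children} are the tiles $ts_e$. A \emph{tiling} of $U$ is a set of tiles whose ranges partition $U$. Every clopen set has a tiling. Let $A^0$ be the free algebra with one generator $t$ of degree $0$ and one generator $\dot t$ of degree $1$ for each tile, both supported on its range, and with
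\[
\partial \dot t = \prod_e ts_e - t.
\]
Then $\Lin A^0$ consists of finitely generated free $\I$-modules.

Write $\sigma \le \tau$, and call $\tau$ a \emph{subdivision} of $\sigma$, if $\tau$ arises from $\sigma$ by repeatedly replacing a tile with its children. This generates an equivalence relation on tilings. Replacements of different tiles commute, so equivalent tilings have a common subdivision.

\begin{lemma}\label{lem:base}
The homology of $A^0(U)$ is concentrated in degree $0$, where it is free abelian on the equivalence classes of tilings of $U$. The group $\Gamma_U$ permutes these classes transitively, with stabilizers of type $F_\infty$.
\end{lemma}

\begin{proof}
For a tiling $\tau$ of $U$, let $A^\tau$ be spanned by the monomials obtained from some $\sigma \le \tau$ by putting dots on some tiles of $\sigma \smallsetminus \tau$. Children have strictly smaller range than their parent. So $\sigma \smallsetminus \tau$ consists of exactly those tiles whose replacement keeps $\sigma$ below $\tau$. It follows that $A^\tau$ is a subcomplex. It also follows that $A^0(U)$ is the direct sum, over the equivalence classes, of the directed unions of the $A^\tau$.

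Filter $A^\tau$ by the number of factors, which is at most $\abs{\tau}$. The associated graded complex is the sum over $\sigma \le \tau$ of the tensor products of the acyclic complexes $\Z\dot t \to \Z t$, $t \in \sigma \smallsetminus \tau$. Only $\sigma = \tau$ contributes to homology. This proves the first statement.

Counting the tiles of each type assigns to a tiling a non-zero vector in $\N^{r+1}$. Subdivision acts on these vectors through \eqref{eq:matrix} and increases every coordinate. So in the semigroup of non-zero vectors modulo subdivision every equation $a = b + x$ is solvable. This semigroup is therefore a group, namely $H$. Thus any two tilings of $U$ have equivalent vectors, and hence have subdivisions with the same vector. These subdivisions differ by an element of $\Gamma_U$.

An element stabilizes the class of $\tau$ if and only if it takes one subdivision of $\tau$ to another. The iterated children of the tiles of $\tau$ are pairwise distinct. So the stabilizer is the group of type-preserving forest pair diagrams with roots $\tau$. This is the topological full group of the one-sided shift of finite type with matrix $(a_{ij})$, restricted to a disjoint union of cylinders, one for each tile of $\tau$. The matrix is irreducible and not a permutation matrix, and such groups are of type $F_\infty$ by \cite[Theorem~6.21]{Mat15}.
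\end{proof}

\subsection{Models}

A \emph{model} is now an algebra obtained from $A^0$ by adjoining finitely many variables of positive degree, and \emph{$k$-models} are defined as before.

\begin{lemma}\label{lem:finite2}
If $A$ is a model, then $A(U)$ is of finite type over $\Gamma_U$ for every $U$.
\end{lemma}

\begin{proof}
Filter by the total degree $p$ of the adjoined generators. The $p$th quotient is the direct sum of the complexes $m \cdot A^0(U')$, where $m$ is a monomial of degree $p$ in the adjoined generators and $U'$ is the complement in $U$ of its support.

By Observation~\ref{obs:group}, the $\Gamma_U$-orbit of $\pm m$ is determined by how often each variable occurs and by whether $U'$ is empty. So there are finitely many orbits. The stabilizer of $\pm m$ contains $\Gamma_{U'}$ with finite index. By Lemma~\ref{lem:base}, the homology of $m \cdot A^0(U')$ lies in one degree and is of type $\FP_\infty$ over $\Gamma_{U'}$. It is then also of type $\FP_\infty$ over the stabilizer \cite[Section~VIII.5]{Bro82}. Now induce up to $\Gamma_U$ and apply Lemma~\ref{lem:type}(1).
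\end{proof}

\begin{lemma}\label{lem:one}
If $\Gamma$ is finitely generated, then there is a $1$-model.
\end{lemma}

\begin{proof}
Fix a tiling $\tau$ of $X$, and adjoin variables for the cycles $\gamma\tau - \tau$, where $\gamma$ runs through a finite generating set. Write $\sim$ for homology of tilings in the resulting model. By Lemma~\ref{lem:base}, all tilings of $X$ are homologous. So are all tilings of any one set isomorphic to $X$.

Let $\emptyset \ne V \subsetneq U$, let $\sigma,\sigma'$ be tilings of $V$, and let $\rho$ be a tiling of $U \smallsetminus V$. After subdividing, $\rho$ contains a tiling $\rho_0$ of a set of class $[X] - [V]$. Then $\sigma\rho_0 \sim \sigma'\rho_0$, and so $\sigma\rho \sim \sigma'\rho$. Applying this also to $U \smallsetminus V$, we see that all tilings that refine the partition $\{V, U \smallsetminus V\}$ are homologous. Every tiling of $U$ has a subdivision that refines such a partition, and any two partitions are refined by a common tiling. So $H_0(A)(U) = \Z$.
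\end{proof}

Since $H$ may be infinite, the analogue of Observation~\ref{obs:fg} needs an argument.

\begin{lemma}\label{lem:fg2}
Let $A$ be a $k$-model. The $\I$-module $N = H_k(A)$ is finitely generated if and only if $N(X)$ is finitely generated over $\Gamma$.
\end{lemma}

\begin{proof}
The group $\Gamma$ has at most two orbits on the embeddings of a given $V$ in $X$. This gives one implication.

Conversely, suppose that $N(X)$ is finitely generated. If $V \subsetneq U$, then some set between $V$ and $U$ is isomorphic to $X$. So the submodule generated by $N(X)$ contains the image of every $N(V) \to N(U)$ with $V \subsetneq U$. For a module $M$, let $\overline{M}(U)$ be the quotient of $M(U)$ by all these images. It suffices to show that $\overline{N}(U)$ is finitely generated over $\Gamma_U$, and zero outside finitely many classes $[U]$.

Put $C = \Lin A$. By Lemma~\ref{lem:linear2}, $N$ is a quotient of the module $Z$ in the exact sequence
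\[
0 \to Z \to C_k \to \cdots \to C_0 \to L \to 0.
\]
Restrict this sequence to the poset of non-empty clopen sets. Over the poset the $C_i$ are free. The module $L$ is flat, because it is the directed union, over the clopen partitions of $X$, of the free submodules generated by the characteristic functions of the blocks. The functor $M \mapsto \overline{M}(U)$ is a tensor product over the poset, so it preserves the exactness of the sequence.

We have $\overline{L}(U) = 0$, since $U$ is a disjoint union of two proper subsets. Each $\overline{C}_i(U)$ is a finitely generated free $\Gamma_U$-module, and it is zero outside finitely many classes. So the resulting exact sequence splits and $\overline{Z}(U)$ is a direct summand of $\overline{C}_k(U)$. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:full}]
We may assume that $\Gamma$ is finitely generated, so there is a $1$-model by Lemma~\ref{lem:one}. Let $A$ be a $k$-model. Apply Lemma~\ref{lem:type}(2) to $A(X)$ and to $\Lin A$, using Lemmas~\ref{lem:finite2} and~\ref{lem:linear2}. We find that $\Gamma$ and $L$ are of type $\FP_k$. By Lemma~\ref{lem:fg2}, each of them is of type $\FP_{k+1}$ if and only if $H_k(A)$ is finitely generated. In that case, adjoining finitely many variables gives a $(k+1)$-model. We conclude by induction.
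\end{proof}

\begin{remark}\label{rem:allU}
If $\Gamma$ is of type $\FP_k$, the proof produces a $k$-model. By Lemma~\ref{lem:finite2}, every $\Gamma_U$ is then of type $\FP_k$.
\end{remark}

\section{Examples: Finiteness properties}\label{sec:examples}

In the examples every clopen set is a finite disjoint union of copies of $X$, and $X$ is a disjoint union of several copies of itself. So the groupoids are purely infinite and minimal, and $H$ is finite cyclic. We write $P = P_X$. Embeddings of $X$ in itself act on $P$ from the right by composition.

\subsection{R\"over--Nekrashevych groups}\label{sec:rn}

Let $\Sigma$ be an alphabet with $d \ge 2$ letters and let $X = \Sigma^\omega$. For a word $v$ let $s_v(\xi) = v\xi$. A group $G$ of automorphisms of the tree $\Sigma^*$ is \emph{self-similar} if for all $g \in G$ and $v \in \Sigma^*$ there is a \emph{section} $g|_v \in G$ with $gs_v = s_{g(v)}g|_v$. The group $V_d(G)$ is the topological full group of the groupoid of germs of the maps $s_ugs_v^{-1}$.

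The group $G$ acts freely from the right on the embeddings $m$ of $X$. Let $P/G = P \otimes_{\Z G} \Z$, with basis the cosets $[m]$, and define $\psi[m] = \sum_{x \in \Sigma}[ms_x]$.

\begin{lemma}\label{lem:rn}
Sending $[m]$ to the characteristic function of the range of $m$ gives an exact sequence
\[
0 \longrightarrow P/G \xrightarrow{\ 1-\psi\ } P/G \longrightarrow L \longrightarrow 0.
\]
\end{lemma}

\begin{proof}
Among the cosets that occur in a non-zero element of $(P/G)(U)$, choose one whose range is maximal. Its coefficient is not changed by $1-\psi$. This proves injectivity.

For $\abs{v}$ large, $ms_v$ is of the form $s_ug$. So modulo the image of $1 - \psi$, every element is a combination of cosets $[s_u]$, and we may take all $u$ of the same length. The characteristic functions of the corresponding cylinders are linearly independent. This proves exactness in the middle, and surjectivity is clear.
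\end{proof}

The group $G$ is \emph{contracting} if there is a finite set $\mathcal{N} \subseteq G$ such that, for every $g$, we have $g|_v \in \mathcal{N}$ for all sufficiently long $v$. Each element then has finitely many sections, so we may take $\mathcal{N}$ closed under sections. The next proof is a linear form of the familiar fact that taking sections contracts Rips complexes.

\begin{proof}[Proof of Theorem~\ref{thm:contracting}]
Let $C_p(U)$ be free abelian on the tuples $(m_0,\ldots,m_p)$ of embeddings of $X$ in $U$ that lie in one coset of $G$. With the simplicial differential, $C$ is a resolution of $P/G$. The map $\psi$ lifts to the chain map
\[
\psi(m_0,\ldots,m_p) = \sum (m_0s_{x_0},\ldots,m_ps_{x_p}),
\]
where the sum is over the $d$ tuples of letters for which all $m_is_{x_i}$ have the same range. In each summand,
\[
(m_is_{x_i})^{-1}(m_js_{x_j}) = (m_i^{-1}m_j)|_{x_j}.
\]

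Let $C' \subseteq C$ be spanned by the tuples with $m_i^{-1}m_j \in \mathcal{N}$ for all $i,j$. This is a $\psi$-invariant subcomplex of finitely generated free $\I$-modules. By contraction, $\psi$ is locally nilpotent on $C/C'$, so $1-\psi$ is bijective on $C/C'$. The mapping cones of $1-\psi$ on $C'$ and on $C$ are therefore quasi-isomorphic. The latter resolves $L$ by Lemma~\ref{lem:rn}. Hence $L$ is of type $\FP_\infty$.

The group $V_d(G)$ is finitely presented by \cite[Theorem~5.9]{Nek18}, and Theorem~\ref{thm:full} applies.
\end{proof}

\subsection{Twisted Brin--Thompson groups}

Let $G$ act on $S$, and put $X = (\{0,1\}^\omega)^S$. Let $\tau_g$ be the permutation of coordinates induced by $g \in G$. For a finitely supported function $v \colon S \to \{0,1\}^*$, let $h_v \colon X \to X$ prepend $v(s)$ in each coordinate $s$, and let $\abs{v} \in \N^{(S)}$ record the lengths. Consider the monoid and the group
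\[
M = \N^{(S)} \rtimes G \quad \subseteq \quad \hat M = \Z^{(S)} \rtimes G = \Z \wr_S G,
\]
written multiplicatively. Let $\G \subseteq X \times \hat M \times X$ be the ample groupoid with basic bisections
\[
h_u\tau_gh_v^{-1} = \{(h_u\tau_g\xi,\ \abs{u}\,g\,\abs{v}^{-1},\ h_v\xi) \mid \xi \in X\}.
\]
Its topological full group is $SV_G$, as defined in \cite{BZ22} for faithful actions and in \cite{FWZ26} in general. For an embedding $m$, let $c(m,\xi) \in \hat M$ be the middle coordinate of the element of $m$ with source $\xi$. This function is locally constant in $\xi$, and $c(mm',\xi) = c(m,m'\xi)\,c(m',\xi)$.

We make $P$ a right $\Z M$-module by putting $m \cdot g = m\tau_g$ for $g \in G$ and $m \cdot \ell = \sum_{\abs{v} = \ell} mh_v$ for $\ell \in \N^{(S)}$.

\begin{lemma}\label{lem:tor}
We have $P \otimes_{\Z M} \Z \cong L$ and $\Tor^{\Z M}_i(P,\Z) = 0$ for $i > 0$.
\end{lemma}

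\begin{proof}
The ring $\Z\hat M$ is the directed union of the free left $\Z M$-modules $\Z M\ell^{-1}$, so it is flat. Hence
\[
\Tor_*^{\Z M}(P(U),\Z) = \Tor_*^{\Z\hat M}(P(U) \otimes_{\Z M} \Z\hat M,\Z).
\]
Define a map of right $\hat M$-modules
\[
\Phi \colon P(U) \otimes_{\Z M} \Z\hat M \to C_c(U \times \hat M,\Z) = C(U,\Z) \otimes \Z\hat M
\]
by sending $m \otimes w$ to the characteristic function of $\{(m\xi,\ c(m,\xi)w) \mid \xi \in X\}$. The cocycle identity shows that $\Phi$ is well defined.

We have $m \otimes w = \sum_{\abs{v}=\ell} mh_v \otimes \ell^{-1}w$, and for $\ell$ large each $mh_v$ is of the form $h_u\tau_g$. So the source of $\Phi$ is spanned by the elements $h_u \otimes w$. By the same identity, in any finite combination of these we may assume that all $\abs{u}$ are equal. Their images are then the characteristic functions of the disjoint sets $h_u(X) \times \{\abs{u}w\}$. Thus $\Phi$ is injective, and it is surjective because such functions span.

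The target is a module induced from the trivial subgroup. So the higher Tor groups vanish, and the coinvariants are $L(U)$ by way of $m \mapsto 1_{m(X)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twisted}]
Assume (1)--(3). The Koszul complex of the polynomial ring $\Z[\N^{(S)}]$ with respect to the elements $s-1$, $s \in S$, is $G$-equivariant. It is therefore a resolution of $\Z$ by the left $\Z M$-modules
\[
\Z M \otimes_{\Z G} {\textstyle\bigwedge^k}(\Z S).
\]
The $G$-module $\bigwedge^k(\Z S)$ is the sum, over the orbits of $k$-element subsets, of the modules induced from the sign representations of their stabilizers. For $k \le n$ it is thus of type $\FP_{n-k}$. So is the $k$th term of the resolution, because $\Z M$ is free over $\Z G$.

By dimension shifting, $\Z$ has a free $\Z M$-resolution $F$ that is finitely generated in degrees at most $n$. By Lemma~\ref{lem:tor}, $P \otimes_{\Z M} F$ is a free resolution of $L$. So $L$ is of type $\FP_n$.

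The group $SV_G$ is finitely generated if $G$ is finitely generated and has finitely many orbits. It is finitely presented if $G$ is finitely presented, has finitely many orbits of pairs, and has finitely generated point stabilizers. These are \cite[Theorem~A]{BZ22} and \cite[Theorem~A]{Zar24} for faithful actions, and \cite[Theorem~B]{FWZ26} in general. Theorem~\ref{thm:full} now shows that $SV_G$ is of type $\FP_n$, respectively $F_n$.

For the converse we recall the quasi-retraction of \cite[Section~2]{Zar24}, which does not need faithfulness. Let $o \in X$ have all digits $0$. Define a homomorphism $\iota \colon \hat M \to SV_G$ by sending $g$ to $\tau_g$, and $s \in S$ to the map
\[
0\xi \mapsto 00\xi, \qquad 10\xi \mapsto 01\xi, \qquad 11\xi \mapsto 1\xi
\]
in coordinate $s$. Its image fixes $o$, and $\rho(\gamma) = c(\gamma,o)$ satisfies $\rho\iota = \mathrm{id}$. As $\beta$ runs through a finite generating set of $SV_G$, the elements $\rho(\beta\gamma)\rho(\gamma)^{-1} = c(\beta,\gamma o)$ run through a finite set. This set generates $\hat M$, and $\rho$ is Lipschitz for the right-invariant word metrics.

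Quasi-retracts inherit the properties $F_n$ and $\FP_n$ \cite{Alo94}. So $\hat M$ has the property in question, and so does its retract $G$. Finally, by \cite{BCK15}, if $\Z \wr_S G$ is of type $\FP_n$, then for $1 \le k \le n$ the group $G$ acts on $S^k$ with finitely many orbits and with stabilizers of type $\FP_{n-k}$. This gives (2) and (3).
\end{proof}

\subsection{Stabilizers that are not finitely presented}

By \cite{BB97} there is a right-angled Artin group $K \rtimes \langle\sigma\rangle$ in which $K$ is of type $\FP_\infty$ but not finitely presented. Embed this Artin group in $\mathrm{GL}_N(\Z)$ \cite{HW99}, and let $B = \Z^N \rtimes K$. Then $B$ is of type $\FP_\infty$.

Let $\Sigma = \{0,1\}^N \sqcup \{+,-\}$. For $b \in B$ and $x \in \{0,1\}^N$, define $b(x) \in \{0,1\}^N$ and $b|_x \in B$ by
\[
b \cdot (x + 2\xi) = b(x) + 2\,(b|_x \cdot \xi) \qquad (\xi \in \Z^N),
\]
where the dot is the affine action. Put $b(\pm) = \pm$ and $b|_\pm = \sigma^{\mp1}b\sigma^{\pm1}$. This defines a self-similar action of $B$. It is faithful, because on sequences without signs it is the affine action on $\Z_2^N$.

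Self-similar groups built from Bestvina--Brady groups are used in \cite{LSW25} to produce simple groups that are \emph{not} finitely presented. The two extra letters have the opposite effect.

\begin{lemma}\label{lem:exfp}
The group $G = V_d(B)$ is of type $F_\infty$, and each $\Gamma_U$ is of type $\FP_\infty$.
\end{lemma}

\begin{proof}
Since $P$ is free over $\Z B$, the module $P/B$ is of type $\FP_\infty$. So is $L$, by Lemma~\ref{lem:rn}. By Theorem~\ref{thm:full} and Remark~\ref{rem:allU}, it remains to show that $G$ is finitely presented.

Write $K = F/R$, with $F$ free on a finite set $Y$. Let $\theta_\pm$ be endomorphisms of $F$ that lift $a \mapsto \sigma^{\mp1}a\sigma^{\pm1}$. Since $K \rtimes \langle\sigma\rangle$ is finitely presented, it is presented on $Y \cup \{\sigma\}$ by the relations $\sigma^{\mp1}y\sigma^{\pm1} = \theta_\pm(y)$ and a finite set $D \subseteq R$. Enlarge $D$ so that it contains the words $\theta_\pm\theta_\mp(y)y^{-1}$. Suppose that $R_1 \subseteq R$ is normal in $F$, contains $D$ and is $\theta_\pm$-invariant. Then $\theta_+$ induces an automorphism of $F/R_1$, and $(F/R_1) \rtimes \Z$ satisfies all these relations. Hence
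\begin{equation}\label{eq:Lpres}
R_1 = R.
\end{equation}

The rule for sections lifts to the finitely presented group $\tilde B = \Z^N \rtimes F$. The letters in $\{0,1\}^N$ leave the $F$-component unchanged, and the letters $\pm$ apply $\theta_\pm$ to it. Let $\tilde\R$ be the symmetric monoidal groupoid generated by an object $X$, an action of $\tilde B$ on $X$, and an isomorphism $\alpha \colon X^{\oplus d} \to X$, subject to
\[
b\alpha = \alpha\,\pi_b \bigoplus_{x \in \Sigma} b|_x,
\]
where $\pi_b$ permutes the summands as $b$ permutes $\Sigma$. It is finitely presented as a monoidal groupoid. Indeed, we need the displayed relation only for generators of $\tilde B$. The symmetry is encoded by one transposition, two Coxeter relations, and naturality with respect to each generator.

Let $\R$ be the groupoid of homeomorphisms between finite sums of copies of $X$ that are locally of the form $s_ubs_v^{-1}$. It is a quotient of $\tilde\R$. By the relations, each morphism of $\tilde\R$ can be written as $f_1wf_2^{-1}$, with forests $f_1,f_2$ in $\alpha$ and a permutation $w$ labelled by elements of $\tilde B$. If the morphism is trivial in $\R$, then $f_1 = f_2$, the permutation is trivial, and the labels lie in $R$. So $\R$ is obtained from $\tilde\R$ by imposing the relators $R$.

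Let $\R'$ be obtained by imposing only the relators $D \cup \theta_+(D) \cup \theta_-(D)$. Let $R'$ be the normal subgroup of $F$ of those $r \in R$ for which $r \oplus 1$ is trivial in $\R'$. Because of $\alpha$, this condition does not depend on the positive number of identity summands. For $r \in R$ we have
\begin{equation}\label{eq:split}
\alpha^{-1}r\alpha = r \oplus \cdots \oplus r \oplus \theta_+(r) \oplus \theta_-(r).
\end{equation}
So if $r \in R'$, then $\theta_+(r) \in R'$ if and only if $\theta_-(r) \in R'$.

Consider the normal subgroup $R_1 = \{r \in R' \mid \theta_+(r),\theta_-(r) \in R'\}$, which contains $D$. For $r \in R_1$ we have $\theta_+(r) \in R'$ and $\theta_-\theta_+(r) \in rR' = R'$. Hence also $\theta_+\theta_+(r) \in R'$. Thus $R_1$ is $\theta_+$-invariant, and by symmetry it is $\theta_-$-invariant. By \eqref{eq:Lpres} we get $R' = R$. Now \eqref{eq:split} shows that every $r \in R$ is trivial in $\R'$. So $\R = \R'$ is finitely presented, and Lemma~\ref{lem:low} shows that $G$ is.
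\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Let $G$ be as in Lemma~\ref{lem:exfp}, let $0 \in \Sigma$ be the zero vector, and let $S$ be the orbit of $o = 000\ldots$ in $X$. The orbit is dense, so the action is faithful.

Given distinct $t_1,\ldots,t_k \in S$, choose embeddings $m_i$ of $X$ with $m_i(o) = t_i$ whose ranges are disjoint and do not cover $X$. By Observation~\ref{obs:group}, any two such $k$-tuples of embeddings differ by an element of $G$. So the action is highly transitive.

The stabilizer of $o$ in $B$ is $K$, and $K$ commutes with $s_0$. Hence the group of germs that fix $o$ is $K \times \langle s_0\rangle$. In particular, the stabilizer of $o$ in $G$ retracts onto $K$ and is not finitely presented.

For $0 \le j \le k$, let $G_j$ be the group of elements $g$ that fix $t_1,\ldots,t_k$ and satisfy $gm_i \in m_iK$ for all $i > j$. Then $G_0 \cong K^k \times \Gamma_U$, where $U$ is the complement of the ranges. So $G_0$ is of type $\FP_\infty$.

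By Observation~\ref{obs:group} there is an $f \in G_j$ with $fm_j = m_js_0$ and $fm_i = m_i$ for $i \ne j$. For $\ell \ge 0$ we have
\[
f^\ell G_{j-1}f^{-\ell} = \{g \in G_j \mid gm_js_0^\ell \in m_js_0^\ell K\}.
\]
These groups increase with $\ell$. Their union is the kernel of the homomorphism $G_j \to \Z$ that records the exponent of $s_0$ in the germ at $t_j$. Thus $G_j$ is an ascending HNN extension of $G_{j-1}$.

By induction, the pointwise stabilizer $G_k$ is of type $\FP_\infty$, and hence so is the setwise stabilizer. Theorem~\ref{thm:twisted} shows that $SV_G$ is of type $F_\infty$.
\end{proof}

\end{document}
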